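\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\tM}{\widetilde{M}}
\newcommand{\eps}{\varepsilon}

\title{Rigidity of Lorentzian Tori without Conjugate Points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The theorem of E.~Hopf on tori without conjugate points is extended to Lorentzian surfaces: a complete closed Lorentzian surface without conjugate points is flat. On the torus, completeness may be replaced by the assumption that the metric is homotopic to a flat one. By examples of Bavard and Mounoud, no other homotopy class has this property. The proof sweeps out the torus by families of parallel curves of both causal types, controls them by the Riccati equation, and compares their periods. The corresponding statement is false in every dimension greater than two.
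\end{abstract}

\maketitle

{\small\tableofcontents}

\section{Introduction}

A Riemannian torus without conjugate points is flat. This was proved for surfaces by E.~Hopf \cite{Hopf}, who integrated the Riccati equation over the unit tangent bundle, and in all dimensions by Burago and Ivanov \cite{BI}.

For a Lorentzian metric the unit tangent bundle has infinite volume, and compactness does not imply geodesic completeness. Hopf's statement then fails. Bavard and Mounoud \cite{BM1} showed that the Clifton--Pohl torus has no conjugate points, and that every connected component of the space of Lorentzian metrics on the torus contains a metric without conjugate points. Their non-flat examples are incomplete and are not homotopic to flat metrics. This left open whether Hopf's theorem holds for complete metrics, or for metrics in the component of the flat ones (cf.~\cite{BM1,BM2,Meh}). We answer both questions. All metrics are smooth and all manifolds are connected.

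\begin{definition}
A Lorentzian manifold is \emph{without conjugate points} if no non-zero Jacobi field, along a geodesic of any causal type, vanishes twice.
\end{definition}

\begin{thm}\label{thm:complete}
Let $(M,g)$ be a closed Lorentzian surface without conjugate points. If its null geodesics are complete, then $g$ is flat.
\end{thm}

\begin{thm}\label{thm:homotopic}
Let $g$ be a Lorentzian metric without conjugate points on the two-dimensional torus. If $g$ is homotopic, through Lorentzian metrics, to a flat metric, then $g$ is flat.
\end{thm}

In particular a non-flat metric on the torus has conjugate points if it is conformal to a flat metric, or sufficiently $C^0$-close to one. Together with \cite{BM1}, Theorem~\ref{thm:homotopic} shows that the flat component is the only one in which Hopf's theorem is true. Both theorems fail if only causal geodesics are tested, and both fail in dimension $n\ge3$; see Section~\ref{sec:examples}.

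The method resembles that of the gap theorems of Andersson and Howard \cite{AH}. They sweep out a semi-Riemannian manifold by parallel hypersurfaces, control the shape operators by the Riccati equation, and tilt the family. In the end Stokes' theorem forces an integrand of one sign to vanish. In their work the sign comes from a curvature bound. Here we obtain two families of parallel curves, one for $g$ and one for $-g$, each of which can be tilted through a whole quadrant of directions. The signs come from the hyperbolic angles between members of these families. Two members of one family give an upper bound for the periods, a member of each family gives a lower bound, and the two bounds are compatible only for a flat metric.

\subsection{Background}
The following are the closest earlier results known to us.
\begin{itemize}
\item {\bf Compact perturbations.} A Lorentzian metric on $\R^2$ which is standard outside a compact set and has no timelike conjugate points is flat \cite{ADH}. The same holds in all dimensions and signatures, for complete metrics, if the hypothesis on conjugate points is replaced by a one-sided curvature bound \cite{AH}.
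\item {\bf Tori with a Killing field.} In this case the conclusions of our theorems are due to Bavard and Mounoud \cite{BM2}. Mehidi \cite{Meh} found many further incomplete examples without conjugate points.
\item {\bf Maximizing geodesics on tori.} Closed geodesics on Lorentzian surfaces were studied by Suhr \cite{Suhr}. Jin, Peng and Cui \cite{JPC} constructed foliations by timelike lines on tori of class A with poles.
\end{itemize}
We make no symmetry assumption.

Several steps adapt known arguments. Lemma~\ref{lem:CR} is due to Carri\`ere and Rozoy \cite{CR}. Lemma~\ref{lem:strip} uses asymptotic geodesics as in Aubry--Mather theory \cite{Ban}. Proposition~\ref{prop:closed} is an argument of Busemann \cite{Bus}, and Proposition~\ref{prop:cont} is modelled on \cite{BI,Heber}; both overlap with \cite{JPC}. Convexity inequalities combined with an equality of volumes are used in \cite{CK,ADH}. To our knowledge the exclusion of spiralling null leaves without symmetry, and the comparison of the timelike with the spacelike periods, are new.

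\subsection{Overview of this paper}
Section~\ref{sec:prelim} fixes notation and recalls the facts about foliations of surfaces that we need.

Section~\ref{sec:comp} contains the comparison results for geodesics and for parallel curves.

Section~\ref{sec:null} shows that under the hypotheses of Theorem~\ref{thm:homotopic} both null foliations are topologically linear. It is not needed for Theorem~\ref{thm:complete}.

Section~\ref{sec:rigid} proves that a torus without conjugate points whose null foliations are topologically linear is flat, and gives the examples.

\section{Preliminaries}\label{sec:prelim}

\subsection{Basic Formulas and Results}
After passing to a finite cover and scaling, we may assume that $M$ is a torus of area one which carries null vector fields $X,Y$ with $g(X,Y)=-\frac12$. Let $\sigma,\tau$ be the dual coframe, so that
$$
g=-\sigma\tau,\qquad dA=\tfrac12\,\sigma\wedge\tau .
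$$
The future cone is spanned by $X$ and $Y$. Replacing $(g,X,Y)$ by $(-g,X,-Y)$, by $(g,-X,-Y)$ or by $(g,Y,X)$ changes neither the geodesics nor their conjugate points. We call compositions of these operations \emph{changes of sign}. The universal cover of $M$ is $\tM$, and the action of $h\in\Gamma=\pi_1(M)$ on it is written $p\mapsto p+h$.

A future unit timelike vector and its unit normal have the form
$$
Z_\rho=e^{\rho}X+e^{-\rho}Y,\qquad N_\rho=e^{\rho}X-e^{-\rho}Y .
$$
We call $\rho$ the \emph{rapidity}. The geodesic flow preserves the Liouville measure $d\rho\,dA$. Put
$$
\alpha_\rho=-g(Z_\rho,\cdot)=\tfrac12(e^{-\rho}\sigma+e^{\rho}\tau),\qquad
\alpha^*_\rho=g(N_\rho,\cdot)=\tfrac12(e^{-\rho}\sigma-e^{\rho}\tau).
$$
Then $g=-\alpha_\rho^2+(\alpha_\rho^*)^2$, and $\alpha^*_\rho$ plays the role of $\alpha_\rho$ for $(-g,X,-Y)$. Direct calculation gives
\begin{gather}
\alpha_\rho(Z_{\rho'})=\cosh(\rho'-\rho),\label{eq:cal}\\
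\alpha_\rho\wedge\alpha_{\rho'}=\sinh(\rho'-\rho)\,dA,\qquad
\alpha^*_\rho\wedge\alpha_{\rho'}=\cosh(\rho'-\rho)\,dA .\label{eq:wedge}
\end{gather}
By \eqref{eq:cal}, if $\rho$ is a continuous function and $c$ is a future timelike curve, then its length satisfies
\begin{equation}\label{eq:length}
L(c)\le\int_c\alpha_\rho,
\end{equation}
with equality only if $c$ is tangent to $Z_\rho$.

\subsection{Null Foliations}
The integral curves of $X$ and $Y$ are the null geodesics, up to parametrization. We call them \emph{$X$-leaves} and \emph{$Y$-leaves}. We use the following results of Poincar\'e, Bendixson, Kneser and Denjoy, for which see \cite{HH}.

\begin{itemize}
\item[(F1)] Each leaf in $\tM$ is a properly embedded line, and so separates $\tM$.
\item[(F2)] The closed leaves of either foliation of $M$ are essential and parallel, and their union is compact.
\item[(F3)] A half-leaf contained in a compact annulus accumulates on a closed leaf. If a foliation is transverse to the boundary of a compact annulus and has no closed leaf in it, then every leaf runs from one boundary circle to the other. We then say that the foliation \emph{crosses} the annulus.
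\item[(F4)] If a foliation of $M$ has no closed leaves, or only closed leaves, it is topologically conjugate to a linear foliation. We then call it \emph{linearizable}.
\end{itemize}

A future causal curve can cross a given leaf of $\tM$ in only one direction. In particular a timelike curve meets each leaf at most once. Covering a compact subset of $\tM$ by finitely many null coordinate boxes, we see that the causal curves in it have uniformly bounded length in any fixed Riemannian metric. Hence an inextendible causal geodesic in $\tM$ leaves every compact set.

\begin{lemma}[Carri\`ere--Rozoy]\label{lem:CR}
If the null geodesics of $M$ are complete, both null foliations are linearizable.
\end{lemma}

\begin{proof}
Otherwise one foliation has a closed leaf whose holonomy has no fixed point on one side. There is then a transverse arc from which issue pairwise disjoint half-leaves, spiralling towards the closed leaf and never returning to the arc. Extend a parameter $s$ on the arc to be constant on these half-leaves. The gradient of $s$ is a null geodesic field, and if $\lambda$ is the parameter of its flow then the area element is $ds\,d\lambda$. Completeness would make the area of $M$ infinite.
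\end{proof}

\section{Basic Comparison Results}\label{sec:comp}

From now on, except in the examples, $M$ is without conjugate points.

\subsection{Comparisons for Geodesics}

\begin{lemma}\label{lem:once}
Two distinct timelike geodesics in $\tM$ meet at most once.
\end{lemma}

\begin{proof}
Otherwise two future directed geodesic arcs $c_0,c_1$ from $p$ to $q$ bound a disc $D$. No null leaf through $p$ or $q$ enters $D$, since on leaving $D$ it would meet $c_0$ or $c_1$ a second time. So the interior angles of $D$ consist of timelike directions.

Let $c_s$, $0\le s\le1$, be the geodesics from $p$ which fill the angle at $p$, with $c_0$ on the left. For $0<s<1$ the geodesic $c_s$ leaves $D$ at a first point $z(s)\in\partial D\setminus\{p\}$. It is transverse there to each side containing $z(s)$, so $z(s)$ is continuous. As there are no conjugate points, the Jacobi field $\partial_sc_s$ points to the right of $c_s$ at all positive times. Therefore $z(s)$ moves monotonically along the arc $\partial D\setminus\{p\}$, in the direction which goes up $c_0$ to $q$ and then down $c_1$.

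For $s$ near $0$, however, $c_s$ stays to the right of $c_0$ until it has crossed $c_1$, so $z(s)\in c_1\setminus\{q\}$. Likewise $z(s)\in c_0\setminus\{q\}$ for $s$ near $1$. This contradicts the monotonicity.
\end{proof}

Let $U$ be either $\tM$ or the closed strip between two disjoint inextendible timelike geodesics. Write $p\ll q$ if a future timelike curve in $U$ runs from $p$ to $q$. Let $d(p,q)$ be the supremum of the lengths of future causal curves in $U$ from $p$ to $q$.

\begin{prop}\label{prop:max}
Assume that for all $p,q\in U$ the causal curves in $U$ from $p$ to $q$ lie in a compact set. If $p\ll q$, there is exactly one timelike geodesic from $p$ to $q$. It lies in $U$ and has length $d(p,q)$. The function $d$ is smooth on $\{p\ll q\}$, and
$$
d_q\,d(p,q)=\alpha_{\rho_1},\qquad d_p\,d(p,q)=-\alpha_{\rho_0},
$$
where $\rho_0,\rho_1$ are the initial and final rapidities of this geodesic.
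\end{prop}

\begin{proof}
A longest causal curve exists by the Arzel\`a--Ascoli theorem and the upper semicontinuity of length \cite{BEE}. Since $\partial U$ is geodesic, short geodesic arcs between points of $U$ lie in $U$. So the longest curve is a geodesic, and it is timelike because its length is positive. Uniqueness is Lemma~\ref{lem:once}. The last assertions follow from the inverse function theorem and the first variation formula.
\end{proof}

\subsection{Comparisons for Parallel Curves}
Let $\rho$ be a smooth function on $M$ such that the integral curves of $Z=Z_\rho$ are geodesics. Then $\iota_Z\,d\alpha_\rho=0$, so $\alpha_\rho$ is closed. The level sets of its primitive on $\tM$ are a family of parallel spacelike curves. Their shape operator $u$ is defined by $\nabla_NZ=uN$, where $N=N_\rho$. Let $K$ be the sectional curvature, and define the one-form $\omega$ by $\nabla X=\omega\otimes X$.

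\begin{prop}\label{prop:riccati}
With this notation $|u|\le\max|K|^{1/2}$ and $d\rho=u\,\alpha_\rho^*-\omega$. Hence any family of such functions $\rho$ which is uniformly bounded is uniformly Lipschitz.
\end{prop}

\begin{proof}
We have $\nabla_ZZ=\nabla_ZN=0$ and $[Z,N]=-uN$. Computing $R(Z,N)Z=KN$ gives the Riccati equation
$$
Z(u)+u^2=K .
$$
At a maximum or a minimum of $u$ this reads $u^2=K$, which gives the bound. Also $\nabla Z=(d\rho+\omega)\otimes N$, so $d\rho+\omega$ vanishes on $Z$ and takes the value $u$ on $N$.
\end{proof}

\section{Rigidity of the Null Foliations}\label{sec:null}

\subsection{Rigidity Lemmas in Annuli}
The null directions divide each tangent plane into four open quadrants. The velocity of an oriented non-null geodesic stays in one of them.

\begin{lemma}\label{lem:gap}
Let $H\subset M$ be an open annulus bounded by closed null leaves and containing no closed null leaf. Then $H$ contains an essential simple closed non-null geodesic.
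\end{lemma}

\begin{proof}
The holonomy of a boundary leaf has no fixed point on the side of $H$. So $H$ contains closed curves which are transverse to the foliation containing that leaf and arbitrarily $C^1$-close to the leaf. Such curves are transverse to the other foliation as well. Thus $H$ is exhausted by compact annuli crossed by both foliations, and each foliation of $H$ has a circle as its leaf space.

After a change of sign, one of these curves is future timelike. Let $h$ be its class. A closed future causal curve of class $h$ in $H$ goes monotonically once around each leaf space. Covering the closed annulus by null coordinate boxes shows that these curves have bounded Riemannian length. A maximizing sequence for $L$ therefore subconverges to a closed causal curve whose length is at least the supremum, and so is positive.

A closed causal curve of class $h$ which meets a boundary leaf is contained in that leaf, since its lift cannot return to the leaf after leaving it. Hence the limit lies in $H$. It maximizes length locally, so it is a closed timelike geodesic. It meets each leaf once, so it is simple.
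\end{proof}

\begin{lemma}\label{lem:strip}
Let $\gamma_0,\gamma_1$ be simple closed non-null geodesics in the same class $h$, bounding an annulus $B$, with velocities in the same quadrant. (We allow $B$ to be $M$ cut open along $\gamma_0=\gamma_1$.) If one null foliation has no closed leaf in $B$, then neither has the other.
\end{lemma}

\begin{proof}
After a change of sign, $\gamma_0$ and $\gamma_1$ are future timelike and $B$ is crossed by $Y$. Lift $B$ to a strip $\Sigma=\R\times[0,1]\subset\tM$, with coordinates $(t,z)$ such that
$$
dt(Y)=0,\qquad dz(Y)>0,\qquad dt(X)>0,
$$
and $h$ acts by $t\mapsto t+1$. Label the boundary so that $\gamma_i=\{z=i\}$. ``To the right'' means towards larger $z$, and ``periodic'' means invariant under $h$. Timelike curves and $X$-leaves are graphs over the $t$-axis, and we parametrize them by $t$. Future timelike curves cross $X$-leaves from left to right, and $dz(X)<0$ on $\partial\Sigma$. Proposition~\ref{prop:max} applies to $\Sigma$. Let $\ell_i$ be the length of one period of $\gamma_i$.

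\smallskip
\emph{Step 1: There is a periodic, continuous, unit timelike field $Z$ on $\Sigma$ which is tangent to geodesics and to $\gamma_0$, and a $C^1$ function $b$ with $db=-g(Z,\cdot)$.}

Fix $p\in\gamma_0$ and put $p_j=p-jh$. For $q\in\Sigma$ and large $j$ we have $p_j\ll q$. Consider the direction at $q$ of the geodesic from $p_j$. By Lemma~\ref{lem:once} it turns monotonically towards $X$ as $j$ increases. So it has a limit $Z(q)$, which is timelike or parallel to $X$. The direction field $Z$ is periodic and tangent to $\gamma_0$.

The geodesics tangent to $Z(q)$ and $Z(q')$ cannot cross transversally, for then two geodesics through $p_j$ would meet again. It follows that $Z$ is continuous, and that each of these geodesics is tangent to $Z$ as long as it stays in $\Sigma$. We call these geodesics the leaves of $Z$.

Suppose that some leaf of $Z$ is null. In the future it cannot leave $\Sigma$ through $\gamma_1$, where $X$ points inwards. Nor can it reach $\gamma_0$, where $Z$ is timelike. By (F3), $Z$ then has a periodic null leaf. Take $q$ on this leaf, and let $q_j$ be the point with $t(q_j)=t(q)-1$ on the geodesic from $p_{j+1}$ to $q$. It lies to the left of the null leaf, so a future directed $Y$-segment joins it to $q-h$. Hence
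$$
d(p_{j+1},q_j)\le d(p_{j+1},q-h)=d(p_j,q)\le d(p_{j+1},q)-\ell_0 .
$$
The arc from $q_j$ to $q$ thus has length at least $\ell_0$. But it converges in $C^1$ to a null arc, a contradiction.

So $Z$ is timelike, and we normalize it to unit length. By Dini's theorem the rapidities converge locally uniformly. By Proposition~\ref{prop:max} the functions $d(p_j,\cdot)-d(p_j,p)$ converge locally in $C^1$ to the required function $b$.

\smallskip
\emph{Step 2: Every periodic timelike geodesic in $\Sigma$ is a leaf of $Z$.}

The function $b(q+h)-b(q)$ is constant, and equals $\ell_0$ on $\gamma_0$. So \eqref{eq:length} gives $\ell_1\le\ell_0$. Reversing the time orientation exchanges the roles of $\gamma_0$ and $\gamma_1$, so $\ell_1=\ell_0$.

Any other periodic timelike geodesic is disjoint from $\gamma_0$, and the same reasoning applies to the strip between the two. Its period therefore has length $\ell_0$, and the equality case of \eqref{eq:length} shows that it is a leaf of $Z$.

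\smallskip
\emph{Step 3: There is no periodic $X$-leaf.}

Suppose that $c$ is one. The periodic leaves of $Z$ form a closed set disjoint from $c$. Replacing $\Sigma$ by the substrip between the nearest two, we may assume that $\gamma_0,\gamma_1$ are its only periodic timelike geodesics.

Let $\lambda$ be the leaf of $Z$ through $q=c(0)$. It crosses $c$ from left to right and is disjoint from its own translates. So $z(\lambda(t+1))>z(\lambda(t))$ for all $t$, and $\lambda$ is asymptotic to $\gamma_1$ in the future and to $\gamma_0$ in the past.

Let $\mu$ be the geodesic through $q$ whose direction is turned slightly from $Z(q)$ towards $X$. By Lemma~\ref{lem:once} it lies between $c$ and $\lambda$, so it is a graph over the whole $t$-axis. The periodic $X$-leaves form a compact subset of the interior of the annulus. If the turn is small enough, $\mu$ is to the right of all of them at some positive time, and to the left of all of them at some negative time.

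The function $z(\mu(t+1))-z(\mu(t))$ is positive at $t=0$. By Lemma~\ref{lem:once} it has at most one zero. So it is positive on $[0,\infty)$ or on $(-\infty,0]$. We treat the first case; the second is the same with time reversed and $\gamma_0$ in place of $\gamma_1$.

The translates $\mu-jh$ increase to a periodic graph. Their directions at $t=0$ cannot accumulate at $Y$, because geodesics close to a $Y$-leaf leave $\Sigma$. So the limit is a periodic causal geodesic. It lies to the right of all periodic $X$-leaves, and hence it is $\gamma_1$.

Since $\mu$ is not tangent to $Z$ at $q$, there is by \eqref{eq:length} a number $\delta>0$ with
$$
L(\mu|_{[0,T]})\le b(\mu(T))-b(q)-\delta\qquad(T\ge1).
$$
For a large integer $T$, follow $\lambda$ from $q$ to $\lambda(T-1)$ and then the geodesic from there to $\mu(T)$. Up to translation, this last arc converges to one period of $\gamma_1$, which is a leaf of $Z$. The whole curve therefore has length $b(\mu(T))-b(q)-o(1)$. For large $T$ it is longer than $\mu|_{[0,T]}$, contrary to Proposition~\ref{prop:max}.
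\end{proof}

\subsection{The Homotopy Class of the Flat Metrics}
Flat Lorentzian tori are complete \cite{Car}, and so are finitely covered by quotients of the Minkowski plane by translations. Thus if $g$ is homotopic to a flat metric, $X$ has winding number zero along every closed curve, relative to a translation invariant framing of the torus.

\begin{prop}\label{prop:linear}
If $g$ is homotopic to a flat metric, both null foliations are linearizable.
\end{prop}

\begin{proof}
Suppose, say, that there is a closed $X$-leaf of class $h$ and also a non-closed $X$-leaf. Let $C_X$ and $C_Y$ be the unions of the closed $X$-leaves and $Y$-leaves of class $\pm h$. These sets are compact. They are disjoint, since otherwise the lifts of two transverse leaves would meet more than once. Each component of $M\setminus(C_X\cup C_Y)$ is an annulus as in Lemma~\ref{lem:gap}.

If $C_Y$ is empty, take a closed geodesic in one of these annuli and cut $M$ along it. The resulting annulus contains a closed $X$-leaf and no closed $Y$-leaf, contrary to Lemma~\ref{lem:strip}.

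So $C_Y$ is not empty. The components with one boundary leaf of each kind are then finite in number, say $2k>0$. Choose closed geodesics $\gamma_1,\dots,\gamma_{2k}$ of class $h$ in them, in cyclic order. The annuli $B_i$ between $\gamma_i$ and $\gamma_{i+1}$ alternately contain closed leaves of $X$ only and of $Y$ only.

If $B_i$ contains closed $X$-leaves, it is crossed by $Y$. We can then foliate it by circles transverse to $Y$, including $\gamma_i$ and $\gamma_{i+1}$. Their tangent field $V$ stays in one of the two half-planes bounded by $\R Y$. By Lemma~\ref{lem:strip} the velocities of $\gamma_i$ and $\gamma_{i+1}$ lie in different quadrants. So across $B_i$ the field $V$ advances by exactly one quadrant, passing $\R X$. Across $B_{i+1}$ it similarly advances by one quadrant, passing $\R Y$.

As the two axes alternate, all these moves have the same sense. Along a simple closed curve transverse to all the circles, $V$ therefore has non-zero winding number relative to the frame $X,Y$. But $V$ is transverse to this essential simple curve, so it has winding number zero relative to a translation invariant framing. Hence $X$ has non-zero winding number, a contradiction.
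\end{proof}

\section{Rigidity of the Metric}\label{sec:rigid}

By Lemma~\ref{lem:CR} and Proposition~\ref{prop:linear}, Theorems~\ref{thm:complete} and~\ref{thm:homotopic} both follow from the next result.

\begin{thm}\label{thm:main}
A Lorentzian torus without conjugate points whose null foliations are both linearizable is flat.
\end{thm}

\subsection{Families of Parallel Curves}
Assume the hypotheses of Theorem~\ref{thm:main}. The linearizations give continuous functions $x,y$ on $\tM$ with the following properties. The function $x$ is constant on $Y$-leaves and strictly increasing along $X$. The function $y$ is constant on $X$-leaves and strictly increasing along $Y$. Each changes by a constant under each element of $\Gamma$, and so differs from a linear function on $\tM=\R^2$ by a bounded one.

By compactness of $M$, $x\to\infty$ along each $X$-leaf while $y$ stays constant, and conversely along $Y$-leaves. So the two linear functions are independent. The map $(x,y)$ is thus a proper local homeomorphism, and hence a homeomorphism $\tM\to\R^2$. It identifies $\Gamma$ with a lattice of translations, and we scale it so that this lattice has covolume $2$.

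In these coordinates $p\ll q$ if and only if $x(p)<x(q)$ and $y(p)<y(q)$. So $\tM$ is globally hyperbolic, $d$ is continuous \cite{BEE}, and Proposition~\ref{prop:max} applies with $U=\tM$.

The periods of a continuous closed one-form $\alpha$ on $M$ define a linear functional $\xi$ on $\R^2$. A primitive of $\alpha$ on $\tM$ differs from $\xi(x,y)$ by a bounded function. Consequently, if $\alpha(X)>0$ and $\alpha(Y)>0$, then $\xi(1,0)>0$ and $\xi(0,1)>0$. For two closed forms,
\begin{equation}\label{eq:stokes}
\int_M\alpha\wedge\alpha'=2\bigl(\xi(1,0)\,\xi'(0,1)-\xi(0,1)\,\xi'(1,0)\bigr).
\end{equation}

Let $\Gamma_+$ be the set of $h=(h^1,h^2)\in\Gamma$ with $h^1,h^2>0$, and call $h^1/h^2$ the \emph{slope} of $h$. These slopes are dense in $(0,\infty)$.

\begin{prop}\label{prop:closed}
For $h\in\Gamma_+$ there is a smooth function $\rho_h$ on $M$ such that the integral curves of $Z_{\rho_h}$ are closed geodesics of class $h$, all of the same length $\ell(h)$. The function $\rho_h$ depends only on the slope of $h$, and is strictly increasing in the slope.
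\end{prop}

\begin{proof}
The function $f(p)=d(p,p+h)$ is smooth on $M$. By Proposition~\ref{prop:max}, $p$ is critical exactly when the geodesic from $p$ to $p+h$ projects to a closed geodesic. In that case $d(p,p+nh)=nf(p)$ for all $n\geq1$.

Let $p,p'$ be critical, and choose $j$ with $p\ll p'+jh$ and $p'\ll p+jh$. The reverse triangle inequality gives
$$
nf(p)\ge(n-2j)f(p')
$$
for large $n$, so $f(p)\ge f(p')$. Thus the minimum and the maximum of $f$ agree, and every point is critical. Let $\rho_h(p)$ be the initial rapidity of the geodesic from $p$ to $p+h$.

The last assertion follows from Lemma~\ref{lem:once}. Two of these geodesics through $p$ with the same slope meet again and so coincide. If the slopes differ, they meet only at $p$, so their order at $p$ is their order at infinity.
\end{proof}

Write $\xi_h$ for the periods of the closed form $\alpha_{\rho_h}$. By \eqref{eq:length},
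\begin{equation}\label{eq:support}
\xi_h(h)=\ell(h),\qquad \xi_h(h')\ge\ell(h')\quad(h'\in\Gamma_+).
\end{equation}

\begin{prop}\label{prop:cont}
The functions $\rho_h$ extend to a continuous function $\rho_m(p)$ of $(m,p)\in(0,\infty)\times M$, strictly increasing in the slope $m$.
\end{prop}

\begin{proof}
Fix $m$. Choose $h_j,h_j'\in\Gamma_+$ with slopes $m_j\uparrow m$ and $m'_j\downarrow m$, strictly monotonically. Let $\rho^-=\lim\rho_{h_j}$ and $\rho^+=\lim\rho_{h_j'}$. By Proposition~\ref{prop:riccati} the convergence is uniform and $\rho^\pm$ are continuous. It suffices to prove that $\rho^-=\rho^+$.

Let $W$ be the set of unit vectors $Z_\rho$ with $\rho^-\le\rho\le\rho^+$. It is compact. It is invariant under the geodesic flow, because the graphs of $\rho_{h_j}$ and $\rho_{h_j'}$ are invariant. Let $c$ be a lifted unit speed geodesic with velocity in $W$, and let $R$ be a limit of $(c(T)-c(0))/T$ along a sequence $T\to\infty$. By Lemma~\ref{lem:once}, $c$ lies between the closed geodesics of classes $h_j$ and $h_j'$ through $c(0)$. So $R=\kappa\,(m,1)$ for some $\kappa\ge0$.

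Fix $j$ and write $h_j=k\,(m_j,1)$. If $0<\kappa'<\kappa$ and $n$ is the integer part of $\kappa'T/k$, then $c(0)+nh_j\ll c(T)$ for large $T$ in the sequence. Since $c$ is maximizing,
$$
T=d(c(0),c(T))\ge n\,\ell(h_j)=nk\,\xi_{h_j}(m_j,1).
$$
Hence $\kappa\,\xi_{h_j}(m_j,1)\le1$. Both components of $\xi_{h_j}$ are positive, so $\xi_{h_j}(R)\le m/m_j$. By \eqref{eq:cal} this says
$$
\limsup_{T\to\infty}\frac1T\int_0^T\cosh(\rho-\rho_{h_j})\,dt\le\frac m{m_j},
$$
where $\rho$ is the rapidity of $c'(t)$.

Integrate over $W$, using the invariance of the Liouville measure and Fatou's lemma for bounded functions. Then let $j\to\infty$. The result is
$$
\int_W\bigl(\cosh(\rho-\rho^-)-1\bigr)\,d\rho\,dA\le0 .
$$
So $W$ has measure zero, and $\rho^-=\rho^+$ by continuity.
\end{proof}

Each form $\alpha_{\rho_m}$ is a uniform limit of closed forms, and so is closed. Write its periods as
$$
\xi_m(1,0)=\tfrac12\,re^{-\theta},\qquad \xi_m(0,1)=\tfrac12\,re^{\theta},\qquad r>0 .
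$$
Then $r$ and $\theta$ are continuous in $m$. If $\rho_i,r_i,\theta_i$ belong to the slope $m_i$, then \eqref{eq:wedge} and \eqref{eq:stokes} give
\begin{equation}\label{eq:sinh}
r_1r_2\sinh(\theta_2-\theta_1)=\int_M\sinh(\rho_2-\rho_1)\,dA .
\end{equation}

\begin{lemma}\label{lem:onto}
The map $m\mapsto\theta$ is an increasing homeomorphism of $(0,\infty)$ onto $\R$.
\end{lemma}

\begin{proof}
It is strictly increasing by \eqref{eq:sinh}. We show that $\theta\to\infty$ as $m\to\infty$; the other end is symmetric.

The function $d$ is continuous and $\Gamma$-invariant, and $d(p,q)=0$ when $y(p)=y(q)$. So for every $\eps>0$ there is $\delta>0$ such that $d(p,q)\le\eps$ whenever
$$
0\le x(q)-x(p)\le1,\qquad 0\le y(q)-y(p)\le\delta .
$$
Cutting a high iterate of a closed geodesic into such pieces gives $\ell(h)\le\eps\,(h^1+h^2/\delta)$. Therefore, as the slope of $h$ tends to infinity,
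$$
0<\xi_h(1,0)\le\xi_h(h)/h^1=\ell(h)/h^1\longrightarrow0 .
$$
By \eqref{eq:support} with a fixed $h'$, the other component $\xi_h(0,1)$ stays bounded away from zero. Hence $\theta\to\infty$.
\end{proof}

\subsection{The Rigidity Result}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:onto} we may use $\theta\in\R$ as the parameter, and write $\rho_\theta$ and $r(\theta)$.

As $\theta_2\downarrow\theta_1$, the positive function $\rho_{\theta_2}-\rho_{\theta_1}$ tends to zero uniformly. So \eqref{eq:sinh} implies
$$
\frac d{d\theta}\int_M\rho_\theta\,dA=r(\theta)^2 .
$$
The function $\sinh$ is convex on $[0,\infty)$ and $M$ has area one. Applying Jensen's inequality to \eqref{eq:sinh} we obtain, for $t>0$,
\begin{equation}\label{eq:upper}
\sinh\Bigl(\int_{-t}^{t}r^2\,d\theta\Bigr)\le r(t)\,r(-t)\,\sinh 2t .
\end{equation}

Everything so far applies equally to $(-g,X,-Y)$, with the coordinates $(x,-y)$. This gives continuous functions $\rho^*_\theta$ and $r^*(\theta)$, for $\theta\in\R$, such that $r^*$ also satisfies \eqref{eq:upper}. The form $\alpha^*_{\rho^*_\theta}$ is closed, with periods $\frac12r^*e^{-\theta}$ on $(1,0)$ and $-\frac12r^*e^{\theta}$ on $(0,1)$.

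Pair the two forms which have the same parameter $\theta$. By \eqref{eq:wedge} and \eqref{eq:stokes},
\begin{equation}\label{eq:lower}
P(\theta):=r(\theta)\,r^*(\theta)=\int_M\cosh(\rho_\theta-\rho^*_\theta)\,dA\ge1 .
\end{equation}

Put
$$
s=\int_{-t}^t r^2\,d\theta,\qquad s^*=\int_{-t}^t (r^*)^2\,d\theta,\qquad F(t)=\int_{-t}^tP\,d\theta .
$$
By \eqref{eq:lower} and the Cauchy--Schwarz inequality, $2t\le F\le\sqrt{ss^*}$. The function $v\mapsto\log\sinh(e^v)$ is convex, because $w\coth w$ is increasing for $w>0$. Using this and then \eqref{eq:upper} for $r$ and $r^*$,
$$
\sinh F\le\sqrt{\sinh s\,\sinh s^*}\le\sqrt{P(t)P(-t)}\,\sinh2t\le\tfrac12F'(t)\,\sinh2t .
$$
Thus $F'/\sinh F\ge2/\sinh2t$, which says that the quotient
$$
Q(t)=\frac{\tanh(F(t)/2)}{\tanh t}
$$
is non-decreasing. Now $Q\ge1$ since $F\ge2t$, while $Q(t)\le1/\tanh t\to1$ as $t\to\infty$. So $Q\equiv1$, that is $F(t)=2t$. It follows from \eqref{eq:lower} that $P\equiv1$ and $\rho^*_\theta=\rho_\theta$ for all $\theta$.

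Choose $\theta$ belonging to the slope of some $h\in\Gamma_+$. Then $\rho=\rho_\theta=\rho_\theta^*$ is smooth, and both $\alpha_\rho$ and $\alpha^*_\rho$ are closed. Their local primitives are coordinates in which $g=-\alpha_\rho^2+(\alpha_\rho^*)^2$ is the Minkowski metric.
\end{proof}

\subsection{Examples}\label{sec:examples}
In both examples $a$ is a smooth, positive, non-constant periodic function. The first shows that spacelike geodesics cannot be left out of the hypotheses, in contrast with the theorem of \cite{ADH}.

\begin{example}
The metric $-dt^2+a(t)^2dz^2$ on the torus is conformal to a flat metric and has curvature $a''/a\not\equiv0$. It is complete, because the conserved quantities $a^2\dot z$ and $g(\dot c,\dot c)$ bound the velocity of each geodesic $c$. The closed unit forms
$$
k\,dz+\sqrt{1+k^2/a^2}\,dt,\qquad k\in\R,
$$
define foliations by geodesics, and every timelike geodesic is a leaf of one of them. Each timelike geodesic therefore carries a nowhere vanishing normal Jacobi field, and has no conjugate points by Sturm's theorem. Null geodesics on a surface never have conjugate points.
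\end{example}

The second shows that the theorem of Burago and Ivanov has no literal Lorentzian analogue.

\begin{example}
On the three-dimensional torus consider the plane wave
$$
g=2\,du\,dv+a(u)^2dz^2 .
$$
It is homotopic to a flat metric, and it is not flat since $R(\partial_z,\partial_u)\partial_u=-(a''/a)\,\partial_z$. The geodesic equations are
$$
\ddot u=0,\qquad (a^2\dot z)^{\displaystyle\cdot}=0,\qquad \ddot v=aa'\dot z^2,
$$
so $g$ is complete. If a geodesic has initial velocity $(\dot u,\dot z,\dot v)=(U,W,V)$, its displacement at time one is
$$
\Delta u=U,\qquad \Delta z=W\int_0^1\frac{a(u_0)^2\,ds}{a(u_0+sU)^2},\qquad \Delta v=V+\phi(U,W),
$$
for a smooth function $\phi$. This map has triangular differential with positive diagonal, so there are no conjugate points. Products with flat Riemannian tori give examples in every dimension $n\ge3$.
\end{example}

We do not know whether every complete Lorentzian $n$-torus without conjugate points is flat or a plane wave.

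\end{document}
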